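\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lt}{\mathbf{L}^2}
\newcommand{\g}{\mathbf{g}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\vf}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Gabor Frames with Prescribed Windows]{Multi-Window Gabor Frames with Prescribed Windows: A Generic Converse of the Density Theorem in Every Dimension}
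\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $n$ linearly independent functions on $\bR^d$ with exponential time-frequency decay generate a Gabor frame for an open dense set of lattices of volume less than $n$. They generate a Riesz sequence for an open dense set of lattices of volume greater than $n$. As a consequence, we determine for a generic lattice the exact number of eigenfunctions of a localization operator that is needed for a multi-window Gabor frame.
\end{abstract}
\maketitle

\section{Introduction}

A region of volume $s$ in the time-frequency plane is expected to carry about $s$ degrees of freedom. If the plane is divided into the cells of a lattice, then slightly more than $s$ measurements per cell should therefore determine a function stably. The density theorem confirms that fewer measurements never suffice. Its converse is much harder, in particular when the measurements are given in advance.

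Let $\pi(z)f(t)=e^{2\pi i\omega\cdot t}f(t-x)$ be the time-frequency shift by $z=(x,\omega)\in\bR^{2d}$, and let $\cV_\vf f(z)=\langle f,\pi(z)\vf\rangle$ be the short-time Fourier transform. Natural measurements for a region are provided by the eigenfunctions of Daubechies' \emph{localization operator} \cite{Da}
\[
H_\sigma f=\int_{\bR^{2d}}\sigma(z)\,\cV_\vf f(z)\,\pi(z)\vf\,dz ,
\]
where the symbol $\sigma\ge0$ is concentrated on the region. A lattice $\Lambda=A\bZ^{2d}$ has volume $s(\Lambda)=|\det A|$, and we write $\cG(g,\Lambda)=\{\pi(\lambda)g:\lambda\in\Lambda\}$. The set of lattices carries the quotient topology of $GL(2d,\bR)/GL(2d,\bZ)$.

D\"orfler and Gr\"ochenig \cite{DG} characterized modulation spaces by the lattice translates of $H_\sigma$. Their key step \cite[Lemma~9]{DG} states that, if the translates of $\sigma$ cover the plane, then the first $n$ eigenfunctions generate a frame $\bigcup_{j\le n}\cG(\vf_j,\Lambda)$ for \emph{some} $n$. The proof is by compactness and gives no information about $n$. D\"orfler and Romero \cite{DR} showed that a sufficiently large multiple of the volume is enough, also for irregular covers. The condition $n>s(\Lambda)$ is necessary. We show that it is generically the exact answer.

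Let $\vf_0(t)=2^{d/4}e^{-\pi|t|^2}$. We call $g\in\Lt(\bR^d)$ \emph{exponentially localized} if $|\cV_{\vf_0}g(z)|\le Ce^{-\eps|z|}$ for some $C,\eps>0$. For localization operators our result takes the following form.

\begin{Th}\label{intro}
Let $\vf\ne0$ be exponentially localized, and let $\sigma\ge0$ be a non-zero symbol with $\int\sigma(z)e^{\eps|z|}dz<\infty$ for some $\eps>0$. Let $\vf_1,\vf_2,\dots$ be orthonormal eigenfunctions of $H_\sigma$ for its positive eigenvalues in decreasing order. Then, for all $\Lambda$ in an open dense set of lattices in $\bR^{2d}$,
\[
\bigcup_{j=1}^n\cG(\vf_j,\Lambda)\ \text{ is a frame for }\Lt(\bR^d)\quad\Longleftrightarrow\quad n>s(\Lambda).
\]
\end{Th}

Only the decay and the linear independence of the eigenfunctions matter. Our main result, Theorem~\ref{main}, says that \emph{any} $n$ linearly independent, exponentially localized windows generate a frame for an open dense set of lattices with $s(\Lambda)<n$, and a Riesz sequence for an open dense set of lattices with $s(\Lambda)>n$.

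Earlier converses of the density theorem are of two kinds. In the first kind, the windows are chosen to fit the lattice. On a non-rational lattice there are $\lfloor s(\Lambda)\rfloor+1$ well-localized windows that generate a frame \cite{JL}, whereas some rational lattices need more \cite{DLT,CP}. In the second kind, the windows are prescribed and have a special structure. For $d=1$ there are sharp results for the Gaussian \cite{Ly,SW}, for the first $n$ Hermite functions \cite{BS,GL1}, and for totally positive functions \cite{GS,GRS}. Recent work treats the first Hermite function \cite{FP,LST} and polynomial multiples of the Gaussian \cite{Le}. For $d>1$ even the Gaussian fails on some lattices of small volume \cite{GL2}. Luef and Wang \cite{LW} proved that it generates a frame on transcendental lattices with $s(\Lambda)<d!/d^d$, and Hermite windows are studied by related methods in \cite{LTW}. Theorem~\ref{main} reaches the critical volume in every dimension and assumes no structure of the windows. Its notion of genericity is topological: we do not prove that the exceptional lattices form a null set.

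The proof consists of three statements that may be useful elsewhere.
\begin{itemize}
\item The theorem holds for every set of Hermite functions that is closed under lowering of indices (Proposition~\ref{hermite}).
\item On a rational lattice, the failure of stability is described by an analytic set. If this set has complex codimension at least two, then suitable arbitrarily small deformations of the lattice restore stability (Proposition~\ref{deform}). The reason is that the Heisenberg commutation relation has no finite-dimensional solution.
\item Arbitrary windows can be contracted holomorphically to Hermite functions. Along the contraction the analytic set escapes to infinity faster than a hypersurface can, and this excludes codimension one (Proposition~\ref{contract}).
\end{itemize}

Section~2 contains the background on Gabor systems, rational lattices, and localization operators. In Section~3 we state Theorem~\ref{main}, prove it, and return to the eigenfunctions. Two lemmas from complex analysis are proved in the appendix.

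\section{Time-Frequency Analysis of Windows and Lattices}

\subsection{Fock Space}
Throughout, $N=2d$, and we identify $(x,\omega)\in\bR^{2d}$ with $x-i\omega\in\bC^d$. The Bargmann transform \cite[Sec.~3.4]{Gr} maps $\Lt(\bR^d)$ unitarily onto the space $\cF$ of entire functions with $\int|F(z)|^2e^{-\pi|z|^2}dz<\infty$. Hermite functions become multiples of the monomials $z^\alpha$. Up to unimodular factors, time-frequency shifts become
\[
\rho(\gamma)F(z)=e^{\pi z\cdot\bar\gamma-\pi|\gamma|^2/2}F(z-\gamma).
\]
With the symplectic form $[\gamma,\gamma']=\im(\bar\gamma\cdot\gamma')$ we have
\begin{equation}\label{weyl}
\rho(\gamma)\rho(\gamma')=e^{\pi i[\gamma,\gamma']}\rho(\gamma+\gamma').
\end{equation}
We use the same letter for a window and for its Bargmann transform. Exponential localization then means that
\begin{equation}\label{loc}
|g(z)|\le C_g\,e^{\pi|z|^2/2-\eps|z|}.
\end{equation}

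\subsection{Gabor Frames and Riesz Sequences}\label{rows}
Let $g_1,\dots,g_n$ satisfy \eqref{loc}. We arrange them as a \emph{row} or as a \emph{column} $\g$. Let $k$ be the number of columns of $\g$, and define the critical volume $s_0$ by
\[
k=n,\ s_0=n\quad\text{for a row},\qquad k=1,\ s_0=1/n\quad\text{for a column}.
\]
The synthesis operator for the lattice $A\bZ^N$ is
\[
D_{\g,A}c=\sum_{\mu\in\bZ^N}\rho(A\mu)\g\,c_\mu,\qquad c\in\ell^2(\bZ^N,\bC^k).
\]
It takes values in $\cF$ or in $\cF^n$. Its Gram matrix $G=D_{\g,A}^*D_{\g,A}$ satisfies $|G(\kappa,\nu)|\le Ce^{-\delta|\kappa-\nu|}$ for some $\delta>0$, and Schur's test gives
\begin{equation}\label{bessel}
\|D_{\g,A}\|\le C_\eps\max_jC_{g_j}.
\end{equation}
Both estimates are locally uniform in $A$.

Let $\cR(\g)$ be the set of lattices for which $D_{\g,A}$ is bounded below. For a row, $\Lambda\in\cR(\g)$ means that $\bigcup_j\cG(g_j,\Lambda)$ is a Riesz sequence. For a column, Ron--Shen duality \cite[Lemma~17]{DG} states that
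\begin{equation}\label{dual}
\bigcup_{j=1}^n\cG(g_j,\Lambda)\text{ is a frame}\quad\Longleftrightarrow\quad\Lambda^\circ\in\cR(\g).
\end{equation}
Here $\Lambda^\circ=\{\gamma:[\gamma,\Lambda]\subseteq\bZ\}$ is the adjoint lattice. The map $\Lambda\mapsto\Lambda^\circ$ is a homeomorphism, and $s(\Lambda^\circ)=1/s(\Lambda)$.

The set $\cR(\g)$ does not change if we pass to another basis of the span of the $g_j$, or if we apply the same $\rho(\zeta)$ to all of them. The next lemma is a form of a theorem of Feichtinger and Kaiblinger \cite{FK}.

\begin{Lem}\label{open}
The set $\cR(\g)$ is open.
\end{Lem}

\begin{proof}
Let $\lambda(A)=\inf\|D_{\g,A}c\|^2/\|c\|^2$. Let $\lambda_R(A)$ be the same infimum over sequences supported in $Q_R=\{1,\dots,R\}^N$. It is continuous in $A$, and by \eqref{weyl} it is unchanged if $Q_R$ is translated. Hence
\[
\lambda_R(A)\|c\|^2\le R^{-N}\sum_{\tau\in\bZ^N}\|D_{\g,A}(\chi_{\tau+Q_R}c)\|^2=\sum_{\kappa,\nu}a_R(\kappa-\nu)\,c_\kappa^*G(\kappa,\nu)c_\nu ,
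\]
where $a_R(\mu)=\prod_j(1-|\mu_j|/R)_+$. By Schur's test, the right side is at most $\|D_{\g,A}c\|^2+CR^{-1}\|c\|^2$. Thus $\lambda\le\lambda_R\le\lambda+C/R$ locally uniformly, and $\lambda$ is continuous.
\end{proof}

\subsection{Rational Lattices}
A lattice $A\bZ^N$ is \emph{rational} if $[A\mu,A\nu]\in\bQ$ for all $\mu,\nu\in\bZ^N$. Such lattices are dense. Fix $q\in\bN$ with $q[A\mu,A\nu]\in2\bZ$ for all $\mu,\nu$. For $z\in\bC^d$ we form the block row
\begin{equation}\label{phi}
\Phi_z(x)=\Big(\sum_{\mu\equiv r\bmod q}e^{2\pi i\mu\cdot x}\,(\rho(A\mu)\g)(z)\Big)_{r\in\bZ^N/q\bZ^N}.
\end{equation}
This variant of the Zibulski--Zeevi matrix \cite{ZZ} has $J=kq^N$ columns. It is $\bZ^N$-periodic in $x$, and by \eqref{loc} it is holomorphic in a tube $\cT=\{x\in\bC^N:|\im x|<\delta\}$. The \emph{degeneracy set} is
\[
Z(\g,A)=\Big\{x\in\cT:\ \bigcap_{z\in\bC^d}\ker\Phi_z(x)\ne\{0\}\Big\}.
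\]
By a \emph{minor} we mean a $J\times J$ determinant whose rows are rows of matrices $\Phi_z$ with $z\in(\bQ+i\bQ)^d$. There are countably many minors, and $Z(\g,A)$ is their common zero set. In particular it is analytic. It does not depend on the choice of a basis in the span of the $g_j$.

\begin{Lem}\label{rat}
Let $A\bZ^N$ be rational.

(i) If $A\bZ^N\in\cR(\g)$, then $Z(\g,A)$ has no real point.

(ii) If some minor is not identically zero, then $D_{\g,A}$ is one-to-one on $\ell^2$.
\end{Lem}

\begin{proof}
(i) A real point of $Z(\g,A)$ gives a sequence $c\ne0$ with $q$-periodic modulus such that $\sum_\mu\rho(A\mu)\g\,c_\mu=0$ pointwise. By dominated convergence, $Gc=0$. For $c^R=\chi_{Q_R}c$ we obtain
\[
\|D_{\g,A}c^R\|^2=-\langle G(c-c^R),c^R\rangle=O(R^{N-1}),
\]
while $\|c^R\|^2\asymp R^N$.

(ii) For $\kappa\in q\bZ^N$, \eqref{weyl} gives
\[
(\rho(-A\kappa)D_{\g,A}c)(z)=\sum_\mu(\rho(A\mu)\g)(z)\,c_{\kappa+\mu}.
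\]
Suppose that $D_{\g,A}c=0$. Taking Fourier series in $\kappa$, we get $\Phi_z(x)\hat c(x)=0$ for almost every $x\in\bR^N$, where $\hat c_r(x)=\sum_{\nu\equiv r}c_\nu e^{-2\pi i\nu\cdot x}$. A non-zero minor vanishes only on a null set of $\bR^N$, so $c=0$.
\end{proof}

\subsection{Eigenfunctions of Localization Operators}

\begin{Lem}\label{eig}
Under the assumptions of Theorem~\ref{intro}, $H_\sigma$ has infinitely many positive eigenvalues, and the corresponding eigenfunctions are exponentially localized.
\end{Lem}

\begin{proof}
The operator is positive and of trace class \cite[Lemma~5]{DG}. As in that lemma, the estimate
\[
|\cV_{\vf_0}H_\sigma f|\le\|f\|_2\|\vf\|_2\;\sigma*|\cV_{\vf_0}\vf|
\]
shows that all functions in its range are exponentially localized.

Since $\langle H_\sigma f,f\rangle=\int\sigma|\cV_\vf f|^2$, the closure of the range contains $\pi(z)\vf$ for every $z$ in the essential support of $\sigma$. This set has positive measure, so it contains infinitely many points $(x,\omega)$ with the same $x$. Distinct modulations of a non-zero function are linearly independent, and so the rank is infinite.
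\end{proof}

\section{From the Density Condition to Frames}

\begin{Th}\label{main}
Let $d,n\ge1$, and let $g_1,\dots,g_n\in\Lt(\bR^d)$ be linearly independent and exponentially localized.

(i) The lattices $\Lambda\subseteq\bR^{2d}$ for which $\bigcup_{j=1}^n\cG(g_j,\Lambda)$ is a frame for $\Lt(\bR^d)$ form an open dense subset of $\{\Lambda:s(\Lambda)<n\}$.

(ii) The lattices for which it is a Riesz sequence form an open dense subset of $\{\Lambda:s(\Lambda)>n\}$.
\end{Th}

In view of Section~\ref{rows}, we must show that $\cR(\g)$ is dense in $\{s>s_0\}$ for rows and for columns. We treat both cases together, beginning with a model system.

\subsection{Hermite Windows}
A finite set $I\subseteq\bN_0^d$ is a \emph{lower set} if $\alpha\in I$ and $\beta\le\alpha$ componentwise imply $\beta\in I$. Fix a lower set with $n$ elements, and let $\p=(z^\alpha)_{\alpha\in I}$, as a row or as a column.

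\begin{Pro}\label{hermite}
The set $\cR(\p)$ is dense in $\{s>s_0\}$.
\end{Pro}

We first find one lattice of critical volume on which the synthesis operator is injective. Then we show that any dilation turns injectivity into stability. For related completeness results in dimension one, see \cite{GHR}.

\begin{Lem}\label{crit}
There is a lattice $A\bZ^N$ of volume $s_0$ such that $D_{\p,A}$ is one-to-one on $\ell^2$.
\end{Lem}

\begin{proof}
We work on $\bR^d$, with the Hermite functions $h_1,\dots,h_n$ that correspond to $\p$. For $a\in\bR^{d-1}$ define the entire functions
\[
G_j(t)=\sum_{l'\in\bZ^{d-1}}h_j(t+a\cdot l',l').
\]
If $d=1$, then $G_j=h_j$. If $d>1$, let $a$ tend to infinity along a ray whose direction has rationally independent coordinates. By dominated convergence, the Gram matrix of the $G_j$ in $\Lt(\bR)$ tends to $\big(\sum_{l'}\langle h_j(\cdot,l'),h_{j'}(\cdot,l')\rangle\big)_{j,j'}$. This matrix is positive definite, because a polynomial that vanishes on $\bR\times\bZ^{d-1}$ is zero.

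We may therefore fix $a$ so that the $G_j$ are linearly independent. Their Wronskian is then non-zero at some $t_0\in\bR$. Approximating derivatives by differences, we find $\beta>0$ with
\begin{equation}\label{caso}
\det\big(G_j(t_0+\beta r)\big)_{0\le r<n,\ 1\le j\le n}\ne0 .
\end{equation}
For $\tau\in\bR$ put $\tilde h_j(t)=e^{2\pi i\tau t_1^2}h_j(\beta t_1+a\cdot t',t')$, and define the partial Zak transforms
\[
\mathcal Z_rf(x,\omega)=\sum_{l\in\bZ^d,\ l_1\equiv r\bmod n}f(x+l)e^{2\pi il\cdot\omega},\qquad0\le r<n.
\]
Take $x=(t_0/\beta,0)$ and $\omega=(\theta-2\tau x_1,0)$. Up to a unimodular factor, $\det(\mathcal Z_r\tilde h_j(x,\omega))$ equals
\[
\sum_{m_r\equiv r\bmod n}\det\big(G_j(t_0+\beta m_r)\big)\,e^{2\pi i(\tau\sum m_r^2+\theta\sum m_r)},
\]
where the sum is over $(m_0,\dots,m_{n-1})\in\bZ^n$. This is an absolutely convergent Fourier series in $(\tau,\theta)$. The tuple $m_r=r$ is the unique minimizer of $\sum(m_r-\frac{n-1}2)^2$, so no other tuple has the same frequency. Thus \eqref{caso} is a Fourier coefficient. For a suitable $\tau$, the real-analytic function $\det(\mathcal Z_r\tilde h_j(x,\omega))$ is consequently non-zero almost everywhere.

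Each $\mathcal Z_r$ is bounded from $\Lt(\bR^d)$ to $\Lt([0,1]^{2d})$. For $(l,b)\in(n\bZ\times\bZ^{d-1})\times\bZ^d$ we have
\[
\mathcal Z_r(\pi(l,b)f)=e^{2\pi i(b\cdot x+l\cdot\omega)}\mathcal Z_rf .
\]
An $\ell^2$-relation for the row $(\tilde h_j)$ on this lattice of volume $n$ therefore gives a vector of Fourier series that is annihilated by $(\mathcal Z_r\tilde h_j)$. So the relation is trivial.

For the column we use the lattice $\bZ^d\times(\frac1n\bZ\times\bZ^{d-1})$ of volume $1/n$. With $\mathcal Z=\sum_r\mathcal Z_r$, $(l,b)\in\bZ^{2d}$, and $0\le u<n$,
\[
\mathcal Z\big(\pi(l,b)\pi(0,\tfrac une_1)f\big)=e^{2\pi i(b\cdot x+l\cdot\omega+ux_1/n)}\sum_re^{2\pi iur/n}\mathcal Z_rf .
\]
The matrix $(e^{2\pi iur/n})$ is invertible, so again every $\ell^2$-relation is trivial.

Finally, $h_j\mapsto\tilde h_j$ is a multiple of a metaplectic operator. Its inverse carries these systems to systems of the $h_j$ on lattices of the same volumes.
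\end{proof}

The next lemma is an elementary counterpart of a principle for abelian varieties: generic vanishing of cohomology becomes vanishing everywhere after a small ample twist \cite{JP}.

\begin{Lem}\label{dil}
If $D_{\p,A}$ is one-to-one on $\ell^2$, then $tA\bZ^N\in\cR(\p)$ for every $t>1$.
\end{Lem}

\begin{proof}
From $\langle F,z^\alpha\rangle=\pi^{-|\alpha|}\partial^\alpha F(0)$ we get
\[
\langle F,\rho(\gamma)z^\alpha\rangle=e^{-\pi|\gamma|^2/2}\big((\pi^{-1}\partial-\bar\gamma)^\alpha F\big)(\gamma).
\]
We claim that for every polynomial $F$ (vector-valued in the column case) there is a polynomial $F_t$ with
\begin{equation}\label{gain}
(D_{\p,tA}^*F_t)(\mu)=e^{-\pi(t^2-1)|A\mu|^2/2}\,W(\mu)\,(D_{\p,A}^*F)(\mu).
\end{equation}
Here $W$ is a $k\times k$ matrix polynomial, independent of $F$, and $W(0)$ is invertible.

For a row, take $F_t(z)=F(z/t)$. Then
\[
\big((\pi^{-1}\partial-t\bar\gamma)^\alpha F_t\big)(t\gamma)=t^{-|\alpha|}\big((\pi^{-1}\partial-\bar\gamma-(t^2-1)\bar\gamma)^\alpha F\big)(\gamma),
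\]
and the binomial expansion involves only indices in $I$. For a column, the map $(F_\alpha)\mapsto\sum_\alpha((\pi^{-1}\partial-\bar\gamma)^\alpha F_\alpha)(\gamma)$ is triangular. Its range is the space of all $\sum_{\alpha\in I}\bar\gamma^\alpha P_\alpha(\gamma)$ with holomorphic polynomials $P_\alpha$. This space is invariant under dilations, so \eqref{gain} holds with $W=1$.

By assumption $D_{\p,A}^*$ has dense range. Hence there are polynomials $F^1,\dots,F^k$ with $D_{\p,A}^*F^j$ as close as we wish to $\delta_0W(0)^{-1}e_j$ in $\ell^2$. By \eqref{gain} and the Cauchy--Schwarz inequality, $D^*_{\p,tA}F^j_t$ is then as close as we wish to $\delta_0e_j$ in $\ell^1$. Let $E$ be the synthesis operator of $F^1_t,\dots,F^k_t$ on $tA\bZ^N$; it is bounded. By \eqref{weyl} and Schur's test we can arrange that $\|E^*D_{\p,tA}-\mathrm{Id}\|\le1/2$. So $D_{\p,tA}$ is bounded below.
\end{proof}

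\begin{proof}[Proof of Proposition~\ref{hermite}]
The set $\mathcal U=Sp(2d,\bR)\cdot\cR(\p)$ is open. By Lemmas~\ref{crit} and~\ref{dil} it contains lattices of every volume greater than $s_0$. Moore's theorem \cite{Mo} states that a closed non-compact subgroup of $SL(N,\bR)$ acts ergodically on $SL(N,\bR)/SL(N,\bZ)$. Hence $\mathcal U$ is dense among the lattices of each such volume. It thus suffices to approximate every rational lattice $A\bZ^N\in\mathcal U$ by elements of $\cR(\p)$.

For symplectic $S$, the lattices $SA\bZ^N$ are rational with the same $q$, and one of them lies in $\cR(\p)$. By Lemma~\ref{rat}(i), some minor of that lattice is non-zero at $x=0$. For the windows $\p$ the series \eqref{phi} are theta series with polynomial coefficients, so this value is a real-analytic function of $S$. Since the symplectic group is connected, it is non-zero for some $S$ arbitrarily close to the identity. For these $S$, Lemmas~\ref{rat}(ii) and~\ref{dil} give $tSA\bZ^N\in\cR(\p)$ for all $t>1$.
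\end{proof}

\subsection{Deformation of Rational Lattices}
Real points of the degeneracy set may be unavoidable on a rational lattice. We now show that they disappear under a deformation, unless they lie on a complex hypersurface of degeneracy. The trace argument in Step~2 is the simplest case of the involutivity of characteristic varieties; see \cite{Ga}.

\begin{Pro}\label{deform}
Let $\g$ be exponentially localized and let $A\bZ^N$ be rational. Assume that $\dim Z(\g,A)\le N-2$ in some tube. Then there is a matrix $A'$ of rank one such that $(A+hA')\bZ^N\in\cR(\g)$ for all sufficiently small real $h\ne0$.
\end{Pro}

\begin{proof}
By Lemma~\ref{planes} there are independent vectors $u,v\in\bR^N$ such that $Z=Z(\g,A)$ meets every plane $x+\bC u+\bC v$ in a discrete set. Choose $a\in\bC^d$ with $[A\mu,a]=u\cdot\mu$ for all $\mu$, and set $A_h\mu=A\mu+h(v\cdot\mu)a$. Then
\[
[A_h\mu,A_h\nu]=[A\mu,A\nu]+hB(\mu,\nu),
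\]
where $B(\mu,\nu)=(u\cdot\mu)(v\cdot\nu)-(v\cdot\mu)(u\cdot\nu)$.

\emph{Step 1. A symbolic calculus.}
On $\ell^2(\bZ^N)$ define the unitary operators $U_\mu c(\kappa)=e^{-\pi ihB(\kappa,\mu)}c(\kappa+\mu)$. They satisfy $U_\mu U_\nu=e^{-\pi ihB(\mu,\nu)}U_{\mu+\nu}$. For a smooth periodic matrix function $f=\sum\hat f(\mu)e^{2\pi i\mu\cdot x}$ let $\Op_h(f)=\sum\hat f(\mu)U_\mu$. Expanding $e^{-\pi ihB}$, we see that $\Op_h(f)\Op_h(f')$ has the asymptotic expansion $\Op_h(f\star f')$ in operator norm, where
\[
f\star f'(x)=\sum_{j\ge0}\frac1{j!}\Big(\frac{ih}{4\pi}\Big)^j(\partial_u\partial'_v-\partial_v\partial'_u)^jf(x)f'(x')\Big|_{x'=x}.
\]
This is the Moyal product. It is associative on formal power series in $h$, and it is local.

Define $\Phi^h_z$ by \eqref{phi}, with $A_h$ in place of $A$ and the same $q$. By \eqref{loc} and Cauchy's estimates, every $h$-derivative of $(\rho(A_h\mu)\g)(z)$ decays exponentially in $\mu$, uniformly for small $h$. Thus $\Phi_z^h$ has a Taylor expansion in $h$ with constant term $\Phi_z$. Its coefficients are holomorphic near $\bR^N$, and its remainders are estimated in the norm $\sum|\hat f(\mu)|$.

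For $c\in\ell^2(\bZ^N,\bC^k)$ put $\vec c=(\chi_{r+q\bZ^N}c)_r\in\ell^2(\bZ^N,\bC^J)$, so that $\|\vec c\|=\|c\|$. The sequence $\Op_h(\Phi^h_z)\vec c$ vanishes outside $q\bZ^N$. At $\kappa\in q\bZ^N$ its value is, by \eqref{weyl},
\[
\sum_\mu e^{-\pi ihB(\kappa,\mu)}(\rho(A_h\mu)\g)(z)\,c_{\kappa+\mu}=\big(\rho(-A_h\kappa)D_{\g,A_h}c\big)(z).
\]
We apply \eqref{bessel} to the reproducing kernel of $\cF$ at $z$ and obtain, uniformly for small $h$,
\begin{equation}\label{test}
\|\Op_h(\Phi^h_z)\vec c\|\le C_z\|D_{\g,A_h}c\|.
\end{equation}

\emph{Step 2. A local left inverse.}
Fix $x_0\in\bR^N$. An intersection of analytic sets is locally a finite intersection. We can therefore stack finitely many $\Phi^h_z$ to a matrix $\Psi^h$ such that, near $x_0$, the rank of $\Psi^0(x)$ is less than $J$ exactly on $Z$. Let $\Psi$ be the Taylor series of $\Psi^h$ in $h$.

Choose affine coordinates $(s,t,y)\in\bC\times\bC\times\bC^{N-2}$ centered at $x_0$ with $\partial_s=\partial_u$ and $\partial_t=\partial_v$. Let $\cO$ be the ring of holomorphic germs at $x_0$, and let $\cO'$ be the subring of germs that depend only on $y$. The ring $\mathcal A=(\cO[[h]],\star)$ contains $\mathcal B=\cO'[[h]]$ in its center. Consider the left $\mathcal A$-module
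\[
M=\mathcal A^J\big/(\text{left submodule generated by the rows of }\Psi).
\]

We claim that $M$ is finitely generated over $\mathcal B$. The $\cO$-module $M/hM$ is the quotient of $\cO^J$ by the rows of $\Psi^0$. By Cramer's rule it is annihilated by the ideal $\mathcal I$ of the $J\times J$ subdeterminants of $\Psi^0$. Near $x_0$, the zero set of $\mathcal I$ meets $\{y=0\}$ at most in $x_0$. By the Nullstellensatz and the Weierstrass preparation theorem \cite[Ch.~2--3]{GR}, $\cO/\mathcal I$ is a finite $\cO'$-module. Hence so is $M/hM$; let $f_1,\dots,f_l\in\cO^J$ represent generators. Every $f\in\mathcal A^J$ can now be written as
\[
f=\sum_jr_jf_j+b\star\Psi+hf'
\]
with $r_j\in\cO'$, a row $b$ over $\cO$, and $f'\in\mathcal A^J$. We repeat this for $f'$, and so on, and sum the resulting power series in $h$. This proves the claim.

Left multiplications by $s$ and $t$ are $\mathcal B$-linear maps of $M$, and
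\[
s\star t-t\star s=\frac{ih}{2\pi}.
\]
Suppose that $M[h^{-1}]\ne0$. Since this module is finitely generated over $\mathcal B[h^{-1}]$, its quotient by some maximal ideal of $\mathcal B[h^{-1}]$ is a non-zero finite-dimensional vector space. The residue field has characteristic zero, and $h\ne0$ in it. On this space a commutator is a non-zero multiple of the identity. Taking traces gives a contradiction.

Thus $M[h^{-1}]=0$, and by finite generation $h^LM=0$ for some $L$. In other words, there is a matrix $b$ over $\mathcal A$ with
\begin{equation}\label{inv}
b\star\Psi=h^L\,\mathrm{Id}.
\end{equation}

\emph{Step 3. Gluing.}
Modulo $h^{L+1}$, equation \eqref{inv} involves finitely many germs, so it holds on a neighborhood of $x_0$. Cover $\bR^N/\bZ^N$ by finitely many such neighborhoods, with data $b_j,\Psi_j$. After multiplying by powers of $h$, we may use the same $L$ for all of them. Let $(\chi_j)$ be a subordinate smooth partition of unity, and let $\tilde b_j$ be the truncation of $\chi_j\star b_j$ at order $L$. Its coefficients are smooth and periodic, and $\sum_j\tilde b_j\star\Psi_j\equiv h^L\mathrm{Id}$ modulo $h^{L+1}$. By Step~1,
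\[
\sum_j\Op_h(\tilde b_j)\Op_h(\Psi^h_j)=h^L\,\mathrm{Id}+O(|h|^{L+1})
\]
in operator norm. Together with \eqref{test} this gives $|h|^L\|c\|\le C\|D_{\g,A_h}c\|$ for small $h$.
\end{proof}

\subsection{Contraction of the Windows}
We connect arbitrary windows to a model system by passing to the leading terms of their Taylor series. This idea is familiar from the least space of de Boor and Ron \cite{BR}.

\begin{Lem}\label{lead}
Let $g_1,\dots,g_n$ be linearly independent entire functions. There exist $\zeta\in\bC^d$, a lower set $I=\{\alpha_1,\dots,\alpha_n\}$, and a vector $b$ of positive integers such that the span of the $\rho(-\zeta)g_j$ has a basis of the form
\begin{equation}\label{normal}
z^{\alpha_j}+\sum_{b\cdot\beta>b\cdot\alpha_j}c_{j\beta}z^\beta,\qquad j=1,\dots,n.
\end{equation}
\end{Lem}

\begin{proof}
Order $\bN_0^d$ first by degree and then lexicographically. This order is compatible with addition. Let $I$ be the set of $\alpha$ for which $\partial^\alpha\g$ is not a linear combination, with meromorphic coefficients, of the preceding $\partial^\beta\g$. Differentiating such a combination shows that $\alpha\notin I$ implies $\alpha+e_l\notin I$. So $I$ is a lower set.

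Choose $\zeta$ such that every initial segment of $(\partial^\alpha\g(\zeta))_\alpha$ has the same rank over $\bC$ as the corresponding segment over the meromorphic functions. This excludes only countably many proper analytic sets. The whole sequence has rank $n$, because the $g_j$ are independent. Hence $|I|=n$, and elimination gives a basis whose first non-zero Taylor coefficients at $\zeta$ are in the positions $\alpha_j$. The zero-free factor in $\rho(-\zeta)$ does not change these positions.

Finally, take an integer $m>\max|\alpha_j|$ and put $b_l=m^d+m^{d-l}$. Then $b\cdot\beta>b\cdot\alpha_j$ whenever $\beta$ comes after $\alpha_j$.
\end{proof}

\begin{Pro}\label{contract}
Let $g_1,\dots,g_n$ be exponentially localized and of the form \eqref{normal}, and let $\p=(z^{\alpha_j})$. Then every rational lattice in $\cR(\p)$ lies in the closure of $\cR(\g)$.
\end{Pro}

\begin{proof}
Let $A\bZ^N\in\cR(\p)$ be rational. For $w\in\bC$ set
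\[
V_w=\operatorname{diag}(w^{b_1},\dots,w^{b_d}),\qquad g_j^w(z)=w^{-b\cdot\alpha_j}g_j(V_wz).
\]
By \eqref{normal} these functions are entire in $(z,w)$, with $\g^0=\p$ and $\g^1=\g$. Let $K=\max b\cdot\alpha_j$. The maximum principle in $w$ and \eqref{loc} give
\begin{align}
|g_j^w(z)|&\le Ce^{\pi|z|^2/2-\eps|z|}&&\text{for }|w|\le1,\label{e1}\\
|g_j^w(z)|&\le Cr^{-K}e^{\pi r^2|z|^2/2}&&\text{for }|w|\le r\le1.\label{e2}
\end{align}
Let $\bD$ be the unit disc. By \eqref{e2}, the minors of $\g^w$ are holomorphic in $(x,w)\in\bC^N\times\bD$, and for $|w|<1$ we regard $Z(\g^w,A)$ as a subset of $\bC^N$. By \eqref{e1}, the minors are continuous on $\cT\times\overline\bD$ for some tube $\cT$.

We claim that there is $c_0>0$ such that
\begin{equation}\label{free}
x\notin Z(\g^w,A)\qquad\text{whenever}\qquad|w|(1+|\im x|)^{2K+1}<c_0 .
\end{equation}
Write $f_\eta(z)=f(z+\eta)$. Then $(\rho(\gamma)f)(z+\eta)=e^{\pi\eta\cdot\bar\gamma}(\rho(\gamma)f_\eta)(z)$. Define $\xi(\eta)\in\bC^N$ by $2\pi i\mu\cdot\xi(\eta)=\pi\eta\cdot\overline{A\mu}$ for all $\mu$. From \eqref{phi} we obtain
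\[
x\in Z(\g^w,A)\quad\Longleftrightarrow\quad x+\xi(\eta)\in Z(\g^w_\eta,A).
\]
The map $\eta\mapsto\im\xi(\eta)$ is a real-linear isomorphism. So we can choose $\eta$ with $|\eta|\le C|\im x|$ such that $x+\xi(\eta)$ is real. By Lemma~\ref{rat}(i), it suffices to show that $A\bZ^N\in\cR(\g_\eta^w)$.

Since $I$ is a lower set, translation by $\eta$ acts on the tuple $\p$ by a matrix $P(\eta)$. Its inverse is $P(-\eta)$, and its norm is at most $C(1+|\eta|)^K$. After this change of basis, the windows $\g^w_\eta$ become
\[
\p+\mathbf e,\qquad\mathbf e=P(-\eta)(\g^w-\g^0)_\eta .
\]
Apply the Schwarz lemma in $w$ and \eqref{e2} with $r=(2+2|\eta|)^{-1}$. Since $r^2|z+\eta|^2\le(|z|^2+1)/2$, we get for $|w|\le r$
\[
|\mathbf e(z)|\le C|w|(1+|\eta|)^{2K+1}e^{\pi|z|^2/4}.
\]
By \eqref{bessel}, $\|D_{\mathbf e,A}\|$ is less than the lower bound of $D_{\p,A}$ if $c_0$ is small. This proves \eqref{free}.

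Now Lemma~\ref{family} applies to the minors. It gives a dense set of $w$ on the unit circle for which $Z(\g^w,A)$ has dimension at most $N-2$ in $\cT$. For these $w$, Proposition~\ref{deform} shows that $A\bZ^N$ lies in the closure of $\cR(\g^w)$.

For $|w|=1$ the matrix $V_w$ is unitary, and $(\rho(V_w\gamma)f)\circ V_w=\rho(\gamma)(f\circ V_w)$. Hence $V_w\cR(\g^w)=\cR(\g)$, and $V_wA\bZ^N$ lies in the closure of $\cR(\g)$. It remains to let $w\to1$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\g$ be the row or the column of the windows. A common time-frequency shift and a change of basis preserve both $\cR(\g)$ and exponential localization. By Lemma~\ref{lead} we may therefore assume \eqref{normal}.

By Lemma~\ref{open} and Proposition~\ref{hermite}, the rational lattices in $\cR(\p)$ are dense in $\{s>s_0\}$. By Proposition~\ref{contract}, the open set $\cR(\g)$ is then dense in $\{s>s_0\}$ as well. The row gives the openness and density in (ii). The column gives them in (i), by \eqref{dual}.

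Finally, the density theorem states that a frame requires $s(\Lambda)\le n$ and a Riesz sequence requires $s(\Lambda)\ge n$; see \cite{He,JL}. Since both sets of lattices are open, these inequalities are strict. \hfill\qed

\begin{rem}
The exceptional set cannot be omitted, and for $d\ge2$ it may contain lattices of arbitrarily small volume. Let $g_j=g_j'\otimes g_j''$ and $\Lambda=\Lambda'\times\Lambda''$. If the $g_j$ generate a frame on $\Lambda$, then the $g'_j$ generate a frame on $\Lambda'$. This forces $s(\Lambda')\le n$, however dense $\Lambda''$ is.
\end{rem}

\subsection{The Number of Eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{intro}]
By Lemma~\ref{eig}, Theorem~\ref{main} applies to $\vf_1,\dots,\vf_n$ for every $n$. Let $\mathcal U_n$ be the set of lattices with $n-1<s(\Lambda)<n$ on which these windows generate a frame. Then $\bigcup_n\mathcal U_n$ is open and dense. On $\mathcal U_n$, further windows preserve the frame property, and fewer windows are excluded by Theorem~\ref{main}(i).
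\end{proof}

For a generic lattice it does not even matter which eigenfunctions are selected. Moreover, the characterization of the modulation spaces $\mathbf M^p_m$ in \cite{DG} holds with a projection of the smallest possible rank in place of $H_\sigma$, and without a covering condition on $\sigma$.

\begin{Cor}
Under the assumptions of Theorem~\ref{intro}, there is a dense $G_\delta$-set of lattices $\Lambda$ such that the following holds for every finite non-empty $F\subseteq\bN$.

(i) If $|F|<s(\Lambda)$, then $\bigcup_{j\in F}\cG(\vf_j,\Lambda)$ is a Riesz sequence.

(ii) If $|F|>s(\Lambda)$, then it is a frame. In this case, let $P_F$ be the orthogonal projection onto the span of $\{\vf_j:j\in F\}$. For $1\le p\le\infty$ and every polynomially moderate weight $m$,
\[
\|f\|_{\mathbf M^p_m}\asymp\big\|\big(m(\lambda)\,\|P_F\pi(\lambda)^*f\|_2\big)_{\lambda\in\Lambda}\big\|_{\ell^p}.
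\]
\end{Cor}

\begin{proof}
For each $F$, the union of the two sets in Theorem~\ref{main} is open and dense in the space of all lattices. Intersect these countably many sets and use Baire's theorem. The norm equivalence holds for every multi-window Gabor frame with Schwartz windows \cite[Thm.~2]{DG}.
\end{proof}

\appendix
\section{Two Lemmas on Analytic Sets}

We use standard facts on analytic sets and pseudoconvexity from \cite{GR,Ho}. The first lemma is a version of the classical lemma of Koopman and Brown on good directions \cite{KB}.

\begin{Lem}\label{planes}
Let $Z$ be an analytic subset of an open set in $\bC^N$ with $\dim Z\le N-2$. Then there are linearly independent $u,v\in\bR^N$ such that $Z\cap(x+\bC u+\bC v)$ is discrete for every $x\in\bC^N$.
\end{Lem}

\begin{proof}
We use the following consequence of stratification and the rank theorem. Given a holomorphic map on an analytic set, the set is a countable union of complex manifolds, each of which is mapped submersively onto a locally closed submanifold.

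First let $Y$ be analytic in an open subset of $\bC^m$, with $\dim Y<m$. The set
\[
S=\{(x,u):x+tu\in Y\text{ for all small }t\in\bC\}
\]
is analytic, since it is locally given by $\partial_u^jf(x)=0$ for $j\ge0$ and the equations $f$ of $Y$. Suppose that $(x,u)\mapsto u$ maps a piece of $S$ submersively onto an open set. Then it has a local holomorphic section $x(u)$ near some $u_0$. By the identity theorem, $x(u)+tu\in Y$ for all $(u,t)$ near $(u_0,0)$. For small $t\ne0$ the Jacobian $\det(x'(u_0)+t\,\mathrm{Id})$ is non-zero, so $Y$ has an interior point. This is impossible.

Thus the directions that occur in $S$ lie in countably many complex submanifolds of positive codimension, and these meet $\bR^m$ in a null set. For almost every $u\in\bR^m$, every complex line parallel to $u$ therefore meets $Y$ in a countable set.

Choose such a $u\ne0$ for $Y=Z$. The image of $Z$ in $\bC^N/\bC u$ is a countable union of submanifolds of positive codimension. Choose a non-zero real direction $v$ in the quotient that works for all of them. Then every $Z\cap(x+\bC u+\bC v)$ is a countable analytic set, and hence discrete.
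\end{proof}

\begin{Lem}\label{family}
Let $N\ge2$. Let $f_1,f_2,\dots$ be holomorphic on $\bC^N\times\bD$ and $\bZ^N$-periodic in $x$, and assume that they extend continuously to $\cT\times\overline\bD$ for some tube $\cT$. Assume that, for some $K,c_0>0$, they have no common zero $(x,w)$ with
\[
|w|(1+|\im x|)^K<c_0 .
\]
Then, for a dense set of $w\in\partial\bD$, the common zero set of the $f_j(\cdot,w)$ in $\cT$ has dimension at most $N-2$.
\end{Lem}

\begin{proof}
We may assume that $c_0<1$. Let $X$ be the common zero set in $\bC^N\times\bD$. Let $X_1$ be the union of its irreducible components of codimension one. The complement $\Omega$ of $X_1$ is connected and pseudoconvex.

\emph{Step 1. $X_1$ is a union of fibers $\bC^N\times\{w\}$.}
Fix $x'\in\bC^{N-1}$ with $|x'|<1$. In the variable $\zeta=e^{2\pi ix_1}$, the slice of $X_1$ at $x'$ is empty or a curve in $\bC^*\times\bD$. Its complement is a domain of holomorphy that contains the Reinhardt domain
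\[
\{(\zeta,w):|w|(2+|\log|\zeta||)^K<c_0\}.
\]
By Laurent expansion, it also contains the logarithmically convex hull of this domain. Since $\log(2+|t|)=o(|t|)$, the hull is $\bC^*\times\{|w|<2^{-K}c_0\}$.

Now let $\delta_1(x,w)=\sup\{r:(x+te_1,w)\in\Omega\text{ for }|t|<r\}$. By pseudoconvexity, $-\log\delta_1$ is plurisubharmonic on $\Omega$ or identically $-\infty$. We have just seen that it equals $-\infty$ on an open set, so it does everywhere. Thus $\Omega$ is invariant under complex translations in $x_1$. The same argument applies to the other coordinates.

\emph{Step 2. Reduction to two functions.}
Let $f$ be one of the $f_j$ that is not identically zero. Consider the irreducible components of $\{f=0\}$ in $\cT\times\bD$ that are not fibers. By Step~1, each of them contains a point outside $X$; choose one such point in each. Choose $\eps_j>0$ such that $\sum\eps_j|f_j|$ converges locally uniformly on $\cT\times\overline\bD$. Since $\ell^\infty$ is not a countable union of closed hyperplanes, there is $(t_j)\in\ell^\infty$ such that $f'=\sum t_j\eps_jf_j$ vanishes at none of the chosen points.

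Every component of $\{f=f'=0\}$ in $\cT\times\bD$ now either lies in a fiber or has dimension at most $N-1$. Put
\[
Y_w=\{x\in\cT:f(x,w)=f'(x,w)=0\}.
\]
It follows that $\dim Y_w\le N-2$ for all but countably many $w\in\bD$. It suffices to prove the same bound for a dense set of $w\in\partial\bD$.

\emph{Step 3. Passage to the boundary.}
By a \emph{box} we mean the following data: linear coordinates $x=(x_1,x')$, a product $\Delta\times\Delta'\Subset\cT$ of a disc and a polydisc, and a disc $E$ that meets $\partial\bD$, such that $f$ has no zero on $\partial\Delta\times\overline{\Delta'}\times(\overline E\cap\overline\bD)$. We use only the countably many boxes whose coordinate matrices, centers, and radii have rational real and imaginary parts. For each box define the resultant
\[
R(x',w)=\prod_{\xi\in\Delta,\ f(\xi,x',w)=0}f'(\xi,x',w),
\]
where zeros are counted with multiplicity. The power sums of the factors are Cauchy integrals over $\partial\Delta$. So $R$ is continuous on $\Delta'\times(E\cap\overline\bD)$, holomorphic in $x'$, and holomorphic in $w\in E\cap\bD$.

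The projection of $Y_w\cap(\Delta\times\Delta')$ to $\Delta'$ has finite fibers, and its image is the zero set of $R(\cdot,w)$. Hence $R(\cdot,w)\equiv0$ if and only if $Y_w$ has dimension $N-1$ in the box. By Step~2, $R$ is not identically zero. A holomorphic function with continuous boundary values zero on an arc vanishes identically. Therefore the relatively closed set of $w\in E\cap\partial\bD$ with $R(\cdot,w)\equiv0$ is nowhere dense. For the same reason, the set of $w\in\partial\bD$ with $f(\cdot,w)\equiv0$ is nowhere dense.

By Baire's theorem, a dense set of $w\in\partial\bD$ avoids all these sets. For such $w$ we have $f(\cdot,w)\not\equiv0$, so every point $(x,w)$ with $x\in\cT$ lies in some box. In that box $R(\cdot,w)\not\equiv0$, and thus $\dim Y_w\le N-2$.
\end{proof}

\end{document}
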